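\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,enumerate}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}

\def\R{{\mathbb R}}
\def\Z{{\mathbb Z}}
\def\N{{\mathbb N}}
\def\FH{\operatorname{FHomeo}}
\def\Sym{\operatorname{Sym}}
\def\Mod{\operatorname{Mod}}
\def\cl{\operatorname{cl}}
\def\inter{\operatorname{int}}
\def\sL{{\mathsf L}}
\def\sR{{\mathsf R}}
\def\ep{\varepsilon}

\title{Area-preserving homeomorphisms modulo\\ finite energy have torsion}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that the group of compactly supported area-preserving
homeomorphisms of the disc, modulo its subgroup of finite energy
homeomorphisms, has elements of order two. This answers a question of
Cristofaro-Gardiner, Humili\`ere and Seyfaddini. The same holds for the
sphere, and for the abelianizations of both groups.
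\end{abstract}

\section{Finite energy homeomorphisms}

A {\em Brooks function} counts the copies of a fixed word in an element
of a free group \cite{brooks}. Bestvina, Bromberg and Fujiwara \cite{bbf}
observed that if the words being counted hardly overlap, then a
multiplication disturbs only a bounded number of copies in total. The
counts therefore keep arithmetic information that is erased by
homogenization. They used this to study verbal width. In this note we use
it to find torsion in quotients of groups of area-preserving
homeomorphisms. First we fix the definitions.

Let $\Sigma$ be the closed disc or the sphere, with an area form. Let
$G=G(\Sigma)$ be the group of homeomorphisms that preserve area and
orientation and are the identity near $\partial\Sigma$. Hamiltonians are
smooth and vanish near $\partial \Sigma$. A Hamiltonian $H$ generates an
isotopy $\phi^t_H$, and the {\em Hofer norm} of a Hamiltonian
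diffeomorphism $\psi$ is
$$\|\psi\|=\inf_{\phi_H^1=\psi}\|H\|,\qquad\mbox{where }
\|H\|=\int_0^1(\max H_t-\min H_t)\,dt.$$
An element of $G$ has {\em finite energy} if it is a $C^0$ limit of
Hamiltonian diffeomorphisms with bounded Hofer norms. Such elements form a
normal subgroup $\FH(\Sigma)$.

Cristofaro-Gardiner, Humili\`ere and Seyfaddini proved the simplicity
conjecture by showing that $\FH(\Sigma)\ne G$; see \cite{chs} for the disc
and \cite{chs2} for the sphere. They also showed that $\FH(\Sigma)$
contains $[G,G]$, so that $G/\FH(\Sigma)$ is abelian. For the disc they
asked whether this quotient is torsion-free, and whether it is divisible
\cite[Question 7.7]{chs}. We answer the first of these two questions.

\begin{thm}\label{main}
There is an element $\Psi\in G$ with $\Psi\notin\FH(\Sigma)$ and
$\Psi^2\in[G,G]$. Moreover, each of $G/\FH(\Sigma)$ and $G/[G,G]$ contains
an elementary abelian $2$-group with the cardinality of the continuum.
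\end{thm}

It follows that $G/K$ has torsion whenever
$[G,G]\subset K\subset\FH(\Sigma)$. This covers the Oh--M\"uller group of
hameomorphisms, and also the variant of $\FH$ in which the approximating
Hamiltonians must have a common compact support. Earlier work on these
quotients produced elements of infinite order, using infinite twist maps
\cite{chs,chs2,ps,link,sub}. In particular both groups in
Theorem \ref{main} were known to contain a copy of $\R$. The problem of
identifying them is discussed in \cite{sub}.

The usual way to show that a homeomorphism has infinite energy is to
evaluate spectral invariants on it, and most often these are homogeneous
quasi-morphisms. Homogeneous invariants are of no use for our problem, for
a simple reason.

\begin{lemma}
Suppose that a real valued function $\mu$ on Hamiltonian diffeomorphisms
satisfies $\mu(\psi^n)=n\mu(\psi)$ and $|\mu(\psi)|\le\|\psi\|$. Then
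$|\mu(f)|\le\frac12\|f^2\|$ for every $f$.
\end{lemma}

\proof We have $2|\mu(f)|=|\mu(f^2)|\le\|f^2\|$. \qed
\medskip

The Hofer norm itself behaves very differently. Theorem \ref{main} will be
deduced from a $C^0$ stable form of the next statement.

\begin{thm}\label{hofer}
For every non-empty open set $Z\subset S^2$ and all $\ep,E>0$ there is a
Hamiltonian diffeomorphism $f$ of $S^2$, supported in $Z$, with
$\|f^2\|<\ep$ and $\|f\|>E$.
\end{thm}

\subsection{An outline of the proof of Theorem \ref{hofer}}

The torsion originates in a free group $F$. Kharlampovich and Myasnikov
\cite{km} found elements $g\in[F,F]$ of arbitrarily large commutator
length whose squares have bounded commutator length. Let $F$ act on the
sphere by braiding three discs inside a small disc $B$, and let $f$ be the
image of such a $g$. Then $f^2$ is a product of a bounded number of
commutators supported in $B$, so it has small Hofer norm.

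To bound $\|f\|$ from below, fill almost all of the remaining area with
further discs of the same size, so that there are $k$ discs in all. The
link Floer homology of \cite{link} provides a holomorphic strip, and the
strip expresses the $k$-strand braid of $f$ as a product of half twists
whose number is controlled by $\|f\|$. Polterovich and Shelukhin
\cite{equator} recently used a continuation strip and its braid
factorization, for maps fixing four caps, to solve the equator problem.
The method of Section \ref{floer} is theirs, run with an arbitrary number
of discs. Before that, Morabito \cite{morabito} had bounded linking
numbers by the Hofer norm.

It remains to see that the braid needs many half twists. Real valued
quasi-morphisms cannot show this, since each of them is bounded on our
braids. Here we use the observation from \cite{bbf}. Assign to each letter
of $F$ a pattern of left and right turns in the Farey tree, so that the
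patterns hardly overlap. Along a geodesic, write down the letters of the
patterns in the order in which they occur. A tripod breaks at most six
patterns altogether, so the resulting map $PSL_2(\Z)\to F$ is
multiplicative up to six letters. It therefore remembers commutator length
and not only stable commutator length. Multiplying over all sets of four
strands gives a similar map on $k$-strand braids. It takes the braid of
$f$ to $g^{k-3}$, which is as good as $g$ when $k$ is even.

\section{Extending Brooks' counts to mapping class groups}\label{count}

Let $F$ be free on $x_1,\dots,x_r$, with $r\ge2$. For $g\in F$ let $|g|$
be the least number of factors in an expression of $g$ as a product of
commutators and conjugates of the letters $x_i^{\pm1}$. Then
$d(g,h)=|g^{-1}h|$ is a bi-invariant metric. Moving one factor of a
product to another position costs one commutator, so permuting $n$ factors
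moves the product a distance at most $n$.

For $g\in[F,F]$ the commutator length satisfies
\begin{equation}\label{cl}
|g|\le\cl(g)\le2|g|.
\end{equation}
Indeed, a conjugate of a letter is a commutator times a letter. Collecting
the letters on the right writes $g$ as a product of at most $|g|$
commutators and a word $w\in[F,F]$ with at most $|g|$ letters. The
commutator length of $w$ is at most its number of letters.

We will need the following result. See also the introduction of
\cite{cfh}.

\begin{thm}[Kharlampovich--Myasnikov \cite{km}]\label{km}
There is a constant $N$ such that $\cl(g)$ is unbounded on the set of
$g\in[F,F]$ with $\cl(g^2)\le N$. Equivalently, the abelianization of
$F^{\N}$ has an element of order two.
\end{thm}

Call a map $\Phi$ from a group $\Gamma$ to $F$ a {\em quasi-morphism} with
{\em defect} at most $D$ if
$$d\big(\Phi(\gamma\gamma'),\Phi(\gamma)\Phi(\gamma')\big)\le D
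\qquad\mbox{for all }\gamma,\gamma'\in\Gamma.$$
In this case $|\Phi(1)|\le D$ and $|\Phi(t)\Phi(t^{-1})|\le 2D$, and so
\begin{equation}\label{conj}
d\big(\Phi(t\gamma t^{-1}),\Phi(\gamma)\big)\le 4D+1.
\end{equation}
In particular $\Phi$ is bounded on each conjugacy class.

The next lemma is the tripod argument of \cite[Section 1.1]{bbf}, with the
order of the copies recorded as well as their number. Word valued maps of
a similar kind appear in work of Hartnick and Schweitzer \cite{hs}. Write
$M=PSL_2(\Z)$, and let $M(2)$ be its level two congruence subgroup.

\begin{lemma}\label{read}
There are a homomorphism $\iota:F\to M(2)$ and a quasi-morphism
$\Phi:M\to F$ of defect at most $6$ such that $\Phi(\iota(g))=g$ for all
$g\in F$.
\end{lemma}

\proof
The group $M$ acts on the planar trivalent tree dual to the Farey
tessellation. An oriented segment in the tree has a {\em turn word} in the
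symbols $\sL$ and $\sR$, with one symbol for each interior vertex. This
word is invariant under $M$. Reversing the segment reverses the word and
exchanges $\sL$ with $\sR$. Let $o$ be the midpoint of the edge dual to
the Farey edge from $0$ to $\infty$. We also use $\sL$ and $\sR$ for the
matrices
$\left(\begin{smallmatrix}1&1\\0&1\end{smallmatrix}\right)$ and
$\left(\begin{smallmatrix}1&0\\1&1\end{smallmatrix}\right)$.
If $W$ is a positive word in these matrices then $[o,Wo]$ has turn word
$W$, and it crosses both the Farey edge at $o$ and its $W$-translate in
the direction given by the positive side of $(0,\infty)$.

Put $m_i=10r+2i$. A {\em copy} of $x_i$ in a turn word is a subword
$\sL\sR^{m_i}\sL$, and a copy of $x_i^{-1}$ is a subword
$\sR\sL^{m_i}\sR$. For points $P,Q$ in the tree let $\Phi(P,Q)\in F$ be
the product of the letters whose copies occur along $[P,Q]$, taken in
order. Then $\Phi(Q,P)=\Phi(P,Q)^{-1}$.

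A copy consists of a maximal run of equal symbols together with its two
neighbors, so each symbol belongs to at most two copies. Hence for
$O\in[P,Q]$ we have
$$\Phi(P,Q)=\Phi(P,O)\,z\,\Phi(O,Q),$$
where $z$ has at most two letters. Apply this to the three sides of a
tripod with vertices $P,Q,Q'$ and center $O$. We get
$$\Phi(P,Q)\Phi(Q,Q')=\Phi(P,O)\,z_1z_2\,\Phi(O,Q'),\qquad
\Phi(P,Q')=\Phi(P,O)\,z_3\,\Phi(O,Q'),$$
and these are at distance at most $6$. Therefore
$\Phi(\gamma)=\Phi(o,\gamma o)$ is a quasi-morphism of defect at most $6$.

Now set
$$\iota(x_i)=\sR^{2i}\,\sL^2\,\sR^{m_i}\,\sL^2\,\sR^{2i}\in M(2).$$
A reduced word $g$ gives a path from $o$ to $\iota(g)o$, with one segment
for each letter. The segment for $x_i^{\pm1}$ has a copy of $x_i^{\pm1}$
in its middle, with $2i+1$ further turns at either end. The path does not
backtrack between letters of the same sign. Between letters of opposite
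signs, with indices $i\ne j$, the two segments separate at vertex number
$2\min(i,j)+1$, counting from the junction. Thus tightening the path to a
geodesic leaves all the middle copies intact. Their long runs are
separated from each other, and from the ends, by at most $4r+4<m_1$ turns.
So there are no other copies, and $\Phi(\iota(g))=g$.
\qed
\medskip

Fix $k\ge4$ marked points $p_1,\dots,p_k\in S^2$, and let $\Gamma_k$ be
the mapping class group of the sphere relative to this set. Let
$\Gamma'<\Gamma_k$ be the stabilizer of $c_0=\{p_1,p_2,p_3,p_4\}$.
Forgetting the other points and then acting on slopes defines a
homomorphism
$$\pi:\Gamma'\to\Mod(S^2,c_0)\to M.$$
The second arrow maps the pure mapping class group onto $M(2)$; see
\cite{primer}.

Let $B$ be a closed disc that has $p_1,p_2,p_3$ in its interior and misses
the other marked points. Let $\rho$ be an action of $F$ on $S^2$ by
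homeomorphisms that are supported in $B$ and fix the marked points, and
suppose that $\pi([\rho(g)])=\iota(g)$ for all $g\in F$. Below, a
{\em half twist} may have either sign.

\begin{prop}\label{transfer}
There is a constant $C$ with the following property. If $g\in[F,F]$ and
$[\rho(g)]\in\Gamma_k$ is a product of $m$ half twists, then
$|g^{k-3}|\le C(m+1)$.
\end{prop}

\proof
We imitate the transfer homomorphism. For each set $c$ of four marked
points choose $t_c\in\Gamma_k$ with $t_c(c_0)=c$. When
$c=\{p_1,p_2,p_3,p_j\}$ we choose $t_c$ to have a representative supported
outside $B$. Fix an ordering of the sets $c$, and define
$$\tilde\Phi(\gamma)=\prod_c\Phi\big(\pi(t_{\gamma c}^{-1}\,\gamma\,t_c)\big),
\qquad\gamma\in\Gamma_k.$$
We have
$$t_{\gamma\gamma'c}^{-1}\,\gamma\gamma'\,t_c=
(t_{\gamma\gamma'c}^{-1}\,\gamma\,t_{\gamma'c})
(t_{\gamma'c}^{-1}\,\gamma'\,t_c),$$
and $c\mapsto\gamma'c$ is a bijection. Apply Lemma \ref{read} to each
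factor and then permute the $2\binom k4$ resulting factors. This shows
that $\tilde\Phi$ is a quasi-morphism of defect at most $8\binom k4$. Half
twists form at most two conjugacy classes, so $\tilde\Phi$ is bounded on
them by (\ref{conj}). Hence there is a $C$ such that
$|\tilde\Phi(\gamma)|\le C(m+1)$ whenever $\gamma$ is a product of $m$
half twists.

Now let $\gamma=[\rho(g)]$ with $g\in[F,F]$. It fixes every $c$. For each
of the $k-3$ sets $c=\{p_1,p_2,p_3,p_j\}$, the class $t_c$ commutes with
$\gamma$, and the corresponding factor is $\Phi(\iota(g))=g$. Any other
$c$ has at most two points in $B$. The pure mapping class group of a disc
with at most two marked points is abelian, so the homomorphism
$h\mapsto\pi(t_c^{-1}[\rho(h)]t_c)$ is trivial on $[F,F]$. The
corresponding factor is $\Phi(1)=1$. Thus $\tilde\Phi(\gamma)=g^{k-3}$.
\qed

\section{Some facts about link Floer homology}\label{floer}

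The spectral invariants of \cite{link} are not enough for us. We need the
holomorphic strips behind them, so we recall the setting.

Give the sphere area $1$. Let $D_1,\dots,D_k$ be disjoint smooth closed
discs, all of the same area $A$, where
$$\frac1{k+1}<A<\frac1k,\qquad\mbox{and put}\qquad
\eta=\frac{(k+1)A-1}{2(k-1)}>0.$$
The boundaries of these discs form an $\eta$-monotone link in the sense of
\cite[Definition 1.12]{link}. Let $X=\Sym^k(S^2)\cong{\mathbb{CP}}^k$, and
let $\Delta\subset X$ be the diagonal, a hypersurface of degree $2k-2$.
The product area form descends to a symplectic form $\omega_X$ on
$X\setminus\Delta$, and the torus $T=\partial D_1\times\dots\times\partial
D_k$ is Lagrangian there. On $X\setminus\Delta$ the function
$\Sym H_t(z_1,\dots,z_k)=\sum_iH_t(z_i)$ generates the isotopy induced by
$\phi_H^t$.

The following is contained in Sections 4--6 of \cite{link}. The
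non-vanishing statement is Lemma 6.10 there.

\begin{thm}[Cristofaro-Gardiner--Humili\`ere--Mak--Seyfaddini--Smith]
\label{hf}
Let $V$ be a sufficiently small open neighborhood of $\Delta$.
\begin{enumerate}[(1)]
\item There is a K\"ahler form $\omega_V$ on $X$ that agrees with
$\omega_X$ outside $V$ and gives a projective line area $1$.
\item The Floer homology of $T$ in $(X,\omega_V)$ can be defined using
almost complex structures that are tamed by $\omega_V$ and standard on
$V$. For suitable coefficients it is non-zero.
\end{enumerate}
\end{thm}

We take $V$ disjoint from $D_1\times\dots\times D_k$. The group
$\pi_2(X,T)$ is generated by the classes of the $k$ discs $D_i$ and the
class of a line. Their areas, intersection numbers with $\Delta$ and
Maslov indices are $(A,0,2)$ and $(1,2k-2,2k+2)$ respectively. So every
$\beta\in\pi_2(X,T)$ satisfies
\begin{equation}\label{mono}
\omega_V(\beta)+\eta\,(\beta\cdot\Delta)=\tfrac A2\,\mu(\beta).
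\end{equation}
It follows that non-constant pseudo-holomorphic discs and spheres have
positive Maslov index. Therefore the usual monotone theory \cite{oh}
applies to all Hamiltonians on $X$ that vanish on $V$, and the
continuation maps between their Floer complexes are isomorphisms on
homology. We use the model generated by Hamiltonian chords from $T$ to
$T$. The standard change of variables identifies it with the model
generated by intersection points, and this change does nothing on $V$.

Choose disjoint closed discs $D_i^+$ with $D_i\subset\inter D_i^+$, and
marked points $p_i\in\inter D_i$. Call an orientation preserving
homeomorphism $\psi$ {\em admissible} if $\psi(D_i)\subset\inter D_i^+$
for all $i$. This is a $C^0$ open condition. Composing an admissible
$\psi$ with a homeomorphism supported in $\bigcup D_i^+$, we can make it
fix the marked points. This gives a well defined class
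$b(\psi)\in\Gamma_k$, which is locally constant in the $C^0$ topology.

\begin{prop}\label{strip}
If $\psi=\phi^1_H$ is admissible, then $b(\psi)$ is a product of at most
$(k\|H\|+1)/\eta$ half twists.
\end{prop}

\proof
We may assume that each $H_t$ has mean zero. We will prove the bound with
$1$ replaced by $3/4$. So after a small perturbation we may also assume
that each $\psi(\partial D_i)$ is transverse to $\partial D_i$.

Choose a $C^2$ small function $H^0$ on $S^2$ that, near each circle
$\partial D_i$, is pulled back from a Morse function on the circle. The
chords of $\Sym H^0$ from $T$ to $T$ are constant, and they are the
critical points of a Morse function on $T$. The torus $T$ sweeps out a
compact subset of $X\setminus\Delta$ under the isotopies of $H$ and $H^0$.
Take $V$ with closure disjoint from this set. Multiply $\Sym H$ and
$\Sym H^0$ by a cutoff function, with values in $[0,1]$, that equals $1$
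near this set and $0$ on $V$. Call the resulting smooth Hamiltonians $K$
and $K^0$. Then
$$k\min H_t\le K_t\le k\max H_t,$$
and likewise for $K^0$. Since $k$ is fixed, we can take $H^0$ so small
that $\max|K^0|\le 1/20$.

Use monotone linear homotopies to define the continuation maps
$$CF(K^0)\to CF(K)\to CF(K^0).$$
By Theorem \ref{hf} their composition is not zero. Hence there are chords
$x,x'$ of $K^0$, a chord $y$ of $K$, and continuation strips $u$ from $x$
to $y$ and $u'$ from $y$ to $x'$, both of index zero. Their concatenation
defines a class $\beta\in\pi_2(X,T)$. The total index is $\mu(\beta)$ plus
or minus the difference of the Morse indices of $x$ and $x'$. Thus
$|\mu(\beta)|\le k$.

Add the energy identities for $u$ and $u'$. The two terms
$\int K_t(y(t))\,dt$ cancel. The terms at $x$ and $x'$ contribute at most
$2\max|K^0|$. The terms that come from the two homotopies contribute at
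most $\int_0^1\big(\max(K_t-K^0)-\min(K_t-K^0)\big)dt$. Since energy is
non-negative we obtain
$$0\le\omega_V(\beta)+k\|H\|+4\max|K^0|.$$
Together with (\ref{mono}) and $Ak<1$, this gives
$$\eta\,(\beta\cdot\Delta)\le\tfrac12+k\|H\|+\tfrac15\le k\|H\|+\tfrac34.$$

On $V$ all the Hamiltonians vanish and the complex structure is standard.
So $u$ and $u'$ are holomorphic wherever they lie in $V$. Their boundaries
and their limiting chords lie outside $V$. Therefore they meet $\Delta$ in
finitely many points, each with positive multiplicity, and
$$m:=u\cdot\Delta\le\beta\cdot\Delta.$$
Near each intersection point, compose $u$ with a small generic translation
in an affine chart, and interpolate back to $u$ in the complement of
$\Delta$. The new map meets $\Delta$ in exactly $m$ points, all of them
transverse intersections at smooth points of $\Delta$. Hence the boundary
loop of $u$ is a product of $m$ conjugates of meridians of $\Delta$ in
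$\pi_1(X\setminus\Delta)$. This group is the $k$-strand braid group of the
sphere, and the meridians are half twists.

It remains to identify the boundary loop. The set
$U=\inter D_1^+\times\dots\times\inter D_k^+$ is a contractible subset of
$X\setminus\Delta$, so every path in $X\setminus\Delta$ with endpoints in
$U$ defines a braid. Apart from the chord $y$, the boundary loop lies in
$T\subset U$. We have $y(t)=\phi_H^t(y(0))$. Move $y(0)$ to
$\{p_1,\dots,p_k\}$ inside $D_1\times\dots\times D_k$. As $\psi$ is
admissible, the other endpoint stays in $U$. So the braid of $y$ is the
one traced out by the marked points under $\phi^t_H$. Its image in
$\Gamma_k$ is $b(\psi)^{\pm1}$, the sign depending on conventions.
\qed

\section{Many independent elements of order two}

From now on $N$ is the constant of Theorem \ref{km}. We first carry out
the construction at a single scale.

\begin{prop}\label{scale}
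Let $Z\subset S^2$ be open and non-empty, and let $\delta,E>0$. There are
a closed disc $B\subset Z$ of diameter less than $\delta$, a Hamiltonian
diffeomorphism $f$ supported in $B$, and a non-empty open set
$Z'\subset Z\setminus B$ with the following properties.
\begin{enumerate}[(1)]
\item $f^2$ is a product of $N$ commutators of Hamiltonian diffeomorphisms
supported in $B$.
\item Let $\tau$ be a homeomorphism that is the identity outside $Z'$.
Then every Hamiltonian diffeomorphism that is sufficiently $C^0$ close to
$f\tau$ has Hofer norm greater than $E$.
\end{enumerate}
\end{prop}

\proof
Choose an {\em even} $k\ge4$ so large that $Z$ contains a smooth closed
disc $B$ of area $3/k$ and diameter less than $\delta$. Choose $A$ with
$1/(k+1)<A<1/k$. There is room for discs $D_i\subset D_i^+$ as in
Section \ref{floer}, with $D_1^+,D_2^+,D_3^+$ in the interior of $B$ and
the others in the complement of $B$. We can arrange that $\inter D_k$
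meets $Z$. Let $Z'$ be an open disc whose closure lies in
$Z\cap\inter D_k$ and misses $p_k$.

The pure mapping class group of $(S^2,c_0)$ is generated by Dehn twists
about curves in $\inter B\setminus\bigcup D_i^+$. These twists are
realized by area-preserving diffeomorphisms supported in thin annuli, and
such diffeomorphisms are Hamiltonian in $B$. Since $F$ is free, we obtain
an action $\rho$ of $F$ by Hamiltonian diffeomorphisms that are supported
in $B$, fix every $D_i^+$ pointwise, and satisfy
$\pi([\rho(g)])=\iota(g)$. Let $C$ be the constant that
Proposition \ref{transfer} provides for $\rho$, and put
$$m=\frac{k(E+1)+1}{\eta}.$$
Only now do we choose the element of $F$. By Theorem \ref{km} there is
$g\in[F,F]$ with
\begin{equation}\label{choice}
\cl(g^2)\le N\qquad\mbox{and}\qquad\cl(g)>2C(m+1)+kN.
\end{equation}
Let $f=\rho(g)$. Then (1) holds.

For (2), note that $f\tau$ is admissible. Also $b(f\tau)=[\rho(g)]$,
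because $\tau$ is supported in a disc with no marked points. So a
Hamiltonian diffeomorphism $\psi$ that is close enough to $f\tau$ is
admissible and has $b(\psi)=[\rho(g)]$. Suppose that $\|\psi\|\le E$. By
Proposition \ref{strip}, $[\rho(g)]$ is a product of at most $m$ half
twists. By Proposition \ref{transfer}, $|g^{k-3}|\le C(m+1)$. Since $k$ is
even we can write $g=g^{k-3}(g^2)^{-(k-4)/2}$, and therefore
$$|g|\le C(m+1)+kN/2.$$
In view of (\ref{cl}) this contradicts (\ref{choice}).
\qed
\medskip

\noindent{\em Proof of Theorem \ref{hofer}.}
Suppose that a Hamiltonian diffeomorphism $\theta$ displaces $B$ from
itself. Then any commutator of Hamiltonian diffeomorphisms supported in
$B$ has Hofer norm at most $4\|\theta\|$; see \cite[Section 2.4]{pol}. If
$\delta$ is small enough, $\theta$ can be chosen with
$\|\theta\|<\ep/(4N)$. The map $f$ of Proposition \ref{scale} then has
$\|f^2\|<\ep$ by (1), and $\|f\|>E$ by (2) with $\tau$ the identity.
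\qed
\medskip

To obtain a homeomorphism we multiply such maps together over a sequence
of shrinking discs, much as in Le Roux's work on fragmentation
\cite{leroux}.

\medskip
\noindent{\em Proof of Theorem \ref{main}.}
Rescale the area form, and if $\Sigma$ is the disc embed it in $S^2$.
Extension by the identity does not increase Hofer norms, so
$\FH(\Sigma)\subset\FH(S^2)$. All Hofer norms below are computed on the
sphere. Let $Z_0$ be an open disc whose closure lies in the interior of
$\Sigma$.

For $n=1,2,\dots$ apply Proposition \ref{scale} with
$$Z=Z_{n-1},\qquad\delta=1/n,\qquad E=E_n=n+\sum_{j<n}\|f_j\|,$$
and call the resulting objects $B_n$, $f_n$ and $Z_n$. The discs $B_n$ are
pairwise disjoint and their diameters tend to zero. So any sequence of
area-preserving homeomorphisms, with the $n$th one supported in $B_n$, has
a well defined product in $G$. For $I\subset\N$ put
$$\Psi_I=\prod_{n\in I}f_n.$$

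Write $f_n^2=\prod_{l=1}^N[v_{n,l},w_{n,l}]$, with all the maps supported
in $B_n$. Then
$$\Psi_I^2=\prod_{l=1}^N\Big[\prod_{n\in I}v_{n,l},\
\prod_{n\in I}w_{n,l}\Big]\in[G,G].$$
Since $\Psi_I\Psi_J=\Psi_{I\triangle J}\Psi_{I\cap J}^2$, the assignment
$I\mapsto\Psi_I$ defines a homomorphism $(\Z/2)^{\N}\to G/[G,G]$.

If $I$ is finite then $\Psi_I$ is a Hamiltonian diffeomorphism, so it has
finite energy. Suppose that $I$ is infinite, and that $\Psi_I$ is the
$C^0$ limit of Hamiltonian diffeomorphisms $\psi_i$ of the sphere with
$\|\psi_i\|\le E$. Pick $n\in I$ with $n>E$. Write $\Psi_I=hf_n\tau$,
where $h$ is the product of the earlier factors and $\tau$ is the product
of the later ones. Then $\tau$ is the identity outside $Z_n$. The
Hamiltonian diffeomorphisms $h^{-1}\psi_i$ converge to $f_n\tau$, and
$$\|h^{-1}\psi_i\|\le E+\sum_{j<n}\|f_j\|<E_n.$$
This contradicts Proposition \ref{scale}(2). Hence
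$\Psi_I\notin\FH(\Sigma)$.

We conclude that the kernel of the composition
$$(\Z/2)^{\N}\to G/[G,G]\to G/\FH(\Sigma)$$
consists exactly of the finite sets. The image of $(\Z/2)^{\N}$ in each of
the two groups is therefore an elementary abelian $2$-group with the
cardinality of the continuum. We can take $\Psi=\Psi_{\N}$.
\qed
\medskip

The proof gives elements of order two only, and we do not know whether
$G/\FH(\Sigma)$ has torsion of odd order. It also leaves open the
divisibility part of \cite[Question 7.7]{chs}. The difficulty there is
that a root of one of our maps need not preserve any system of discs.

\end{document}
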